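\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\tp}{\tilde\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{The spectral norm and non-contractible fixed points\\ on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if the fixed points of a Hamiltonian diffeomorphism of the two-torus of area one lie in $m$ homotopy classes, then its spectral norm and its boundary depth are at most $m+5\sqrt m+12$. The linear order is optimal. In particular, spectral norm greater than $18$ forces a non-contractible fixed point, with no further hypothesis. If there is no non-contractible periodic orbit, all iterates have spectral norm at most $10$. This settles in dimension two a time-dependent form of the finiteness problem for the Hofer--Zehnder capacity of the standard torus. The higher-dimensional problem remains open. The proof combines rotation theory with a Viterbo type estimate for Lagrangian submanifolds in certain unbounded subsets of $T^*\T^N$.
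\end{abstract}

\tableofcontents

\section{Introduction and main results}

Spectral invariants and rotation vectors measure a Hamiltonian diffeomorphism in different ways. The former are built from contractible orbits, while the latter record how orbits wind around the manifold. On a closed manifold the Floer homology of a non-trivial homotopy class vanishes, and non-contractible periodic orbits need not exist. They have been found when the Hamiltonian is large on one prescribed set and small on another (\cite{GaLa,BPS,Ka,Is}), and on surfaces under genericity or dynamical assumptions (\cite{Tal,LT,LS}). For autonomous Hamiltonians on aspherical surfaces, spectral invariants were computed from the dynamics in \cite{HLS}. We know of no earlier result in which a fixed lower bound on the spectral norm of an arbitrary Hamiltonian diffeomorphism produces a non-contractible fixed point. We prove such a result for the two-torus.

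\subsection{The problem}

Let $\T^N=\R^N/\Z^N$ and $T^*\T^N=\T^N\times\R^N$, with coordinates $(q,p)$. Homology is taken with coefficients in $\Z_2$.

Let $L\subset T^*\T^N$ be Hamiltonian isotopic to the zero section. By \cite{Sik,Th} it has a {\bf generating function}. This is a smooth function $S:\T^N\times\R^k\to\R$, equal to a nondegenerate quadratic form $Q(\eta)$ outside a compact set, such that $0$ is a regular value of $\partial_\eta S$ and $(q,\eta)\mapsto(q,\partial_qS)$ maps $\{\partial_\eta S=0\}$ diffeomorphically onto $L$. For a large constant $C$ put
$$M_t=H_*(\{S<t\},\{S<-C\}),\qquad -C\le t\le\infty .$$
Up to a shift of degree, $M_\infty=H_*(\T^N)$. For $\alpha\ne0$ in this group let $c(\alpha)$ be the infimum of those $t$ for which $\alpha$ comes from $M_t$.

\begin{definition}\label{d:1}{\rm
The {\bf spectral norm} of $L$ is $\gamma(L)=c([\T^N])-c(pt)$. The {\bf boundary depth} $\beta(L)$ is the infimum of all $e\ge0$ such that
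$$\ker(M_t\to M_\infty)\subset\ker(M_t\to M_{t+e})\quad\mbox{for every }t.$$}
\end{definition}

Neither number depends on $S$ (\cite{V1,Th}).

Give $\T^{2n}$ the standard form $\sum dx_i\wedge dy_i$. For $\varphi\in\Ham(\T^{2n})$ let $\tp:\R^{2n}\to\R^{2n}$ be the time-one map of a lifted Hamiltonian isotopy. It is the unique lift with mean displacement zero. Writing $\tp(x,y)=(X,Y)$, the equations
\begin{equation}\label{e:graph}
q=\Bigl(\frac{x+X}2,\frac{y+Y}2\Bigr),\qquad p=(y-Y,\;X-x)
\end{equation}
define a Lagrangian submanifold $\Gamma(\varphi)\subset T^*\T^{2n}$ that is Hamiltonian isotopic to the zero section. We set $\gamma(\varphi)=\gamma(\Gamma(\varphi))$ and $\beta(\varphi)=\beta(\Gamma(\varphi))$. These agree with the spectral norm \cite{Sch} and the boundary depth \cite{U2} of the Floer complex of contractible orbits; see \cite{MO,LZ}. The proofs of our theorems do not use this agreement.

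The homotopy classes of the fixed points of $\varphi$ form the finite set
$${\cal N}(\varphi)=\{v\in\Z^{2n}\mid \tp(z)=z+v\mbox{ for some }z\in\R^{2n}\}.$$
It contains $0$ by the Conley--Zehnder theorem \cite{CZ}.

\begin{question}\label{q:1}
Is there a constant $C_n$ such that $\gamma(\varphi)\le C_n$ for every $\varphi\in\Ham(\T^{2n})$ with ${\cal N}(\varphi)=\{0\}$?
\end{question}

This is our time-dependent formulation of an old problem. If an autonomous Hamiltonian $H$ has no nonconstant periodic orbit of period at most one, then its time-one map satisfies ${\cal N}=\{0\}$ and $\gamma=\max H-\min H$ (\cite{U1}). A positive answer therefore bounds the Hofer--Zehnder capacity \cite{HZ} of the standard $\T^{2n}$ by $C_n$. For $n=1$ this capacity is the area (\cite{Sib}). For $n\ge2$ its finiteness is an open problem (see \cite[\S2]{Gi}). Zehnder's example \cite{Ze} shows that both statements fail for suitable irrational linear symplectic forms when $n\ge2$.

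We answer Question~\ref{q:1} for $n=1$. We do not settle it, or the finiteness of the capacity, for $n\ge2$.

\subsection{Estimates in terms of fixed point classes}

\begin{theorem}\label{t:main}
Let $\varphi\in\Ham(\T^2)$ and let $m$ be the cardinality of ${\cal N}(\varphi)$. Then
$$\max\{\gamma(\varphi),\beta(\varphi)\}\le m+5\sqrt m+12.$$
In particular, if $\gamma(\varphi)>18$ or $\beta(\varphi)>18$, then $\varphi$ has a non-contractible fixed point.
\end{theorem}

The fixed points may be degenerate and need not be isolated.

\begin{example}{\rm
Let $\varphi$ be generated by $H=f(y)$, where $|f'|<r+1$ for an integer $r\ge0$ and $f'$ takes all values in $[-r,r]$. Then $m=2r+1$. Moreover $\Gamma(\varphi)$ is the graph of $\pm df$, so $\gamma(\varphi)=\max f-\min f$. This can be arbitrarily close to $(r+1)/2=(m+1)/4$. Thus the order of growth in Theorem~\ref{t:main} cannot be improved.}
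\end{example}

\begin{corollary}\label{c:iter}
If $\varphi\in\Ham(\T^2)$ has no non-contractible periodic orbit, that is, ${\cal N}(\varphi^k)=\{0\}$ for all $k\ge1$, then
$$\max\{\gamma(\varphi^k),\beta(\varphi^k)\}\le10\quad\mbox{for all }k\ge1.$$
\end{corollary}

\begin{remark}{\rm
The known bounds on $\gamma$ in terms of $\max_z|\tp(z)-z|$ (\cite{Sh}) do not give these results. Even when ${\cal N}(\varphi)=\{0\}$, conjugation can make the displacement arbitrarily large. Furthermore, Koropecki and Tal \cite{KT} constructed a smooth Hamiltonian diffeomorphism of $\T^2$ with rotation set $\{0\}$ for which almost every lifted orbit is unbounded in every direction. Corollary~\ref{c:iter} applies to it.}
\end{remark}

\subsection{Estimates in terms of the rotation set}

The {\bf rotation set} $\rho(\varphi)\subset\R^2$ consists of all limits of sequences $(\tp^{\,n_i}(z_i)-z_i)/n_i$ with $n_i\to\infty$. By \cite{MZ} it is compact and convex, and $\rho(\varphi^k)=k\rho(\varphi)$. It contains ${\cal N}(\varphi)$, and hence $0$. Theorem~\ref{t:main} will follow from a more precise statement.

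\begin{theorem}\label{t:rot}
Let $\varphi\in\Ham(\T^2)$, let $v\in\Z^2$ be primitive, and let $k_-,k_+,a,b$ be positive integers such that
\begin{description}
\item[(i)] $-k_-<\det(v,u)<k_+$ for all $u\in\rho(\varphi)$;
\item[(ii)] neither $av$ nor $-bv$ belongs to ${\cal N}(\varphi)$.
\end{description}
Then
$$\max\{\gamma(\varphi),\beta(\varphi)\}\le2(k_-+k_+)+a+b+4.$$
\end{theorem}

\begin{corollary}\label{c:growth}
For a primitive $v\in\Z^2$ let $w$ and $\ell$ be the lengths of the intervals $\{\det(v,u)\mid u\in\rho(\varphi)\}$ and $\{t\mid tv\in\rho(\varphi)\}$. Then
$$\max\{\gamma(\varphi^k),\beta(\varphi^k)\}\le(2w+\ell)k+10\quad\mbox{for all }k\ge1.$$
\end{corollary}

\subsection{An estimate for Lagrangian submanifolds}

The symplectic input to Theorem~\ref{t:rot} holds in every dimension.

\begin{theorem}\label{t:lag}
Let $L\subset T^*\T^N$ be Hamiltonian isotopic to the zero section, and let $a_j,b_j>0$ for $j=1,\dots,N$. Suppose that for each $j$ no point of $L$ satisfies
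$$p_1=\dots=p_{j-1}=0,\qquad p_j\in\{a_j,-b_j\}.$$
Then
$$\max\{\gamma(L),\beta(L)\}\le\sum_{j=1}^N2^{N-j}(a_j+b_j).$$
\end{theorem}

\begin{remark}{\rm
For $L$ in a bounded set, a bound of this kind is Viterbo's conjecture for tori. It was proved by Shelukhin \cite{Sh}, and again by Guillermou and Vichery \cite{GV} and by Viterbo \cite{V2}. From the last two papers we take the idea of comparing $L$ with its translates by the group $\T^N$. In Theorem~\ref{t:lag} the momenta $p_2,\dots,p_N$ may be arbitrarily large. For $N=2$ the second condition only asks that $L$ miss two Lagrangian tori. We handle this with an elementary version of the microlocal cut-off and of Tamarkin's separation theorem \cite{Tam}; see Step 1 in the proof of Lemma~\ref{l:circle}.}
\end{remark}

Theorem~\ref{t:lag} is proved in Section 2. Section 3 contains the proofs of Theorem~\ref{t:rot} and Corollary~\ref{c:growth}, and Section 4 those of Theorem~\ref{t:main} and Corollary~\ref{c:iter}. Dimension two is essential in Lemma~\ref{l:straight} and in Franks' theorem, which is recalled in Section 4. The Appendix collects the facts about generating functions that we use.

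\section{Proof of Theorem~\ref{t:lag}}

Let $Z=B\times\R^k$ with $B$ a closed manifold. We call a smooth function $F:Z\to\R$ {\bf tame} if it is the sum of a nondegenerate quadratic form on $\R^k$ and a bounded function with bounded differential. Then $|dF|\ge1$ outside a compact set, so the Palais--Smale condition holds. Put
$$V_t(F)=H_*(Z,\{F<t\}),$$
$$\tau(F)=\inf\{e\ge0\mid V_t(F)\to V_{t+e}(F)\mbox{ is zero for every }t>0\}.$$
The defining property then holds for every $e>\tau(F)$. All unnamed maps between homology groups are induced by inclusions.

\begin{lemma}\label{l:circle}
Let $F(\sigma,\zeta)$ be a tame function on $(\R/\Z)\times Z$, and put $F_0=F(0,\cdot)$. Suppose that for some $a,b>0$ the functions $F-a\sigma$ and $F+b\sigma$ have no critical points on $E=\R\times Z$. Then
$$\tau(F)\le2\tau(F_0)+a+b.$$
\end{lemma}

\noindent{\bf Proof.} Fix $e>\tau(F_0)$. The function $\psi(u)=\max\{bu,-au\}$ is nonnegative, positively homogeneous and subadditive. Define open subsets of $E$ by
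$$\Lambda(s,t)=\{(\sigma,\zeta)\mid F(\sigma,\zeta)+\psi(\sigma-s)<t\}.$$
For $O\subset E$ we write $h(O)=H_*(E,O)$.

\medskip\noindent{\it Step 1. For every $t>0$ the map}
\begin{equation}\label{e:step1}
h(\Lambda(0,t))\longrightarrow h(\Lambda(0,t+e))
\end{equation}
{\it is zero.}

For an open set $O\subset E$ put $O^\pm=O\cap\{\pm\sigma\ge0\}$ and $O^0=O\cap\{\sigma=0\}$. The hypersurface $O^0$ has a tubular neighborhood in $O$, so there is a Mayer--Vietoris sequence
\begin{equation}\label{e:mv}
\cdots\to h(O^0)\to h(O^-)\oplus h(O^+)\to h(O)\to h(O^0)\to\cdots.
\end{equation}
Let $\Lambda=\Lambda(0,t)$, $P=\{F-a\sigma<t\}$ and $R=\{F+b\sigma<t\}$. Then
$$\Lambda^-=P^-,\qquad\Lambda^+=R^+\subset P^+,\qquad\Lambda^0=P^0=R^0=\{0\}\times\{F_0<t\}.$$
In particular $h(\Lambda^0)=V_t(F_0)$.

The gradient of $G=F-a\sigma$ is periodic in $\sigma$, vanishes nowhere, and is large when the $\R^k$-coordinate is large. It is therefore bounded away from zero. The flow of $\nabla G/|\nabla G|^2$ is complete and makes $G:E\to\R$ a trivial fibration. Hence $h(P)=0$, and in the same way $h(R)=0$. By (\ref{e:mv}) the maps
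$$h(\Lambda^0)\to h(\Lambda^-)\oplus h(P^+),\qquad h(\Lambda^0)\to h(R^-)\oplus h(\Lambda^+)$$
are isomorphisms. This has two consequences.
\begin{description}
\item[(1)] Each of the maps $h(\Lambda^0)\to h(\Lambda^\pm)$ is surjective.
\item[(2)] The map $h(\Lambda^0)\to h(\Lambda^-)\oplus h(\Lambda^+)$ is injective, because the first isomorphism factors through it.
\end{description}
By (2) and the sequence (\ref{e:mv}) for $O=\Lambda$, the map $h(\Lambda^-)\oplus h(\Lambda^+)\to h(\Lambda)$ is surjective. With (1) it follows that
$$V_t(F_0)=h(\Lambda^0)\longrightarrow h(\Lambda(0,t))$$
is surjective. These maps commute with increasing $t$. Since $V_t(F_0)\to V_{t+e}(F_0)$ is zero, so is (\ref{e:step1}).

\medskip\noindent{\it Step 2. Families over an interval.}

For an open interval $I\subset\R$ put
$$h_I(t)=H_*\bigl(I\times E,\ \{(s,\sigma,\zeta)\mid s\in I,\ (\sigma,\zeta)\in\Lambda(s,t)\}\bigr).$$
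We claim that if $I$ has length $l$ and $0\in\bar I$, then
\begin{equation}\label{e:step2}
h_I(t)\to h_I\bigl(t+e+(a+b)l\bigr)\quad\mbox{is zero for all }t>0.
\end{equation}
Let $\delta=\sup_{s\in I}\psi(s)$ and $\delta'=\sup_{s\in I}\psi(-s)$. Then $\delta+\delta'\le(a+b)l$. For $s\in I$, subadditivity of $\psi$ gives
$$\Lambda(s,t)\subset\Lambda(0,t+\delta)\subset\Lambda(0,t+\delta+e)\subset\Lambda(s,t+\delta+e+\delta').$$
So the map in (\ref{e:step2}) factors through
$$H_*\bigl(I\times E,\,I\times\Lambda(0,t+\delta)\bigr)\to H_*\bigl(I\times E,\,I\times\Lambda(0,t+\delta+e)\bigr),$$
which is zero by Step 1.

\medskip\noindent{\it Step 3. The family over the circle.}

Let $W$ be the quotient of $\R\times E$ by $(s,\sigma,\zeta)\sim(s+1,\sigma+1,\zeta)$, and let $W_t\subset W$ be given by $(\sigma,\zeta)\in\Lambda(s,t)$. In terms of $u=\sigma-s$ we have
$$W=\R\times(\R/\Z)\times Z,\qquad W_t=\{(u,\sigma,\zeta)\mid F(\sigma,\zeta)+\psi(u)<t\}.$$
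Shrinking $u$ linearly to $0$ preserves every $W_t$. Hence $H_*(W,W_t)=V_t(F)$, compatibly with increasing $t$.

The coordinate $s$ makes $W$ a bundle over $\R/\Z$ with fibre $E$. For $0<\varepsilon<1/2$ cover the circle by the arcs $I_1=(-\varepsilon,\varepsilon)$ and $I_2=(0,1)$. Their intersection consists of $J_1=(-\varepsilon,0)$ and $J_2=(0,\varepsilon)$. We obtain exact sequences, natural in $t$,
$$h_{I_1}(t)\oplus h_{I_2}(t)\longrightarrow V_t(F)\stackrel{\partial}{\longrightarrow}h_{J_1}(t)\oplus h_{J_2}(t).$$
Take $\xi\in V_t(F)$ with $t>0$, and set $t'=t+e+(a+b)\varepsilon$. By (\ref{e:step2}) for $J_1$ and $J_2$, the image of $\xi$ in $V_{t'}(F)$ lies in $\ker\partial$. So it comes from $h_{I_1}(t')\oplus h_{I_2}(t')$. By (\ref{e:step2}) for $I_1$ and $I_2$, it vanishes at the level $t'+e+a+b$. Therefore
$$\tau(F)\le2e+(a+b)(1+\varepsilon).$$
Let $\varepsilon\to0$ and $e\to\tau(F_0)$. \hfill$\Box$

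\medskip
For a generating function $S$ we define the tame function
$$\Delta S(q',\eta',q,\eta)=S(q',\eta')-S(q,\eta).$$

\begin{lemma}\label{l:diff}
If $S$ generates $L$, then $\max\{\gamma(L),\beta(L)\}\le\tau(\Delta S)$.
\end{lemma}

\noindent{\bf Proof.} Both sides make sense for any smooth $S$ that equals $Q$ outside a compact set. A change of $S$ of $C^0$-size $\varepsilon$ changes the left side by at most $2\varepsilon$ and the right side by at most $4\varepsilon$. So we may assume that $S$ is a Morse function.

Let ${\cal C}$ be its filtered Morse complex. By (A1) in the Appendix, ${\cal C}$ is a filtered direct sum of complexes $\langle x\rangle$ with $\partial x=0$ and complexes $\langle x,y\rangle$ with $\partial x=y$. The Morse complex of $-S$ is the dual ${\cal C}^*$, with the signs of the levels reversed. For the product metric, the Morse complex of $\Delta S$ is ${\cal C}\otimes{\cal C}^*$. For a regular value $t$, the group $V_t(\Delta S)$ is the homology of the quotient of ${\cal C}\otimes{\cal C}^*$ by its part below level $t$.

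There are summands $\langle x_+\rangle$ and $\langle x_-\rangle$ at the levels $c([\T^N])$ and $c(pt)$. Then $\langle x_+\otimes x_-^*\rangle$ is a summand of ${\cal C}\otimes{\cal C}^*$ at level $\gamma$. So $V_t(\Delta S)\to V_{t'}(\Delta S)$ is nonzero for regular values $0<t<t'<\gamma$. This gives $\gamma\le\tau(\Delta S)$.

If $\beta>0$, there is a summand $\langle x,y\rangle$ whose two levels differ by $\beta$. Its tensor product with its dual is a summand with four generators, at the levels $\beta,0,0,-\beta$. Only $x\otimes y^*$ remains in the quotient when $0<t<\beta$. As before, $\beta\le\tau(\Delta S)$. \hfill$\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{t:lag}.} Let $S$ generate $L$. Regard $\T^j$ as the subgroup $\T^j\times\{0\}$ of $\T^N$. For $0\le j\le N$ define the tame function
$$F^{(j)}(g,q,\eta,\eta')=S(q+g,\eta')-S(q,\eta),\qquad g\in\T^j.$$
The derivatives of $F^{(j)}$ in $\eta$, $\eta'$ and $q$ vanish exactly when $(q,\eta)$ and $(q+g,\eta')$ represent two points $(q,p)$ and $(q+g,p)$ of $L$ with the same momentum $p$. At such a point $\partial F^{(j)}/\partial g_i=p_i$ for $i\le j$.

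For $j=0$ the two points of $L$ coincide. Since $\{\partial_\eta S=0\}\to L$ is injective, $\eta=\eta'$. Thus $0$ is the only critical value of $F^{(0)}$. It follows that $V_t(F^{(0)})=0$ for all $t>0$, so $\tau(F^{(0)})=0$.

For $j\ge1$, a critical point of $F^{(j)}-\lambda g_j$ yields a point of $L$ with $p_1=\dots=p_{j-1}=0$ and $p_j=\lambda$. By hypothesis there is none for $\lambda=a_j$ or $\lambda=-b_j$. Lemma~\ref{l:circle} with $\sigma=g_j$ gives
$$\tau(F^{(j)})\le2\tau(F^{(j-1)})+a_j+b_j .$$
Hence $\tau(F^{(N)})\le\sum_j2^{N-j}(a_j+b_j)$. The substitution $q'=q+g$ turns $F^{(N)}$ into $\Delta S$, and Lemma~\ref{l:diff} completes the proof. \hfill$\Box$

\section{Proofs of Theorem~\ref{t:rot} and Corollary~\ref{c:growth}}

The rotation set controls displacement only in the long run. On the two-torus a bound in one rational direction can be turned into a pointwise bound by a conjugation.

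\begin{lemma}\label{l:straight}
Let $\varphi\in\Ham(\T^2)$ satisfy $\rho(\varphi)\subset\R\times(-k_-,k_+)$ for positive integers $k_\pm$. Then there is an area-preserving diffeomorphism $\chi$ of $\T^2$, symplectically isotopic to the identity, such that the Hamiltonian lift $(x,y)\mapsto(X,Y)$ of $\chi\varphi\chi^{-1}$ satisfies everywhere
\begin{equation}\label{e:vert}
-(k_-+1)<Y-y<k_++1 .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $\Phi$ be the diffeomorphism of the cylinder ${\mathbb A}=(\R/\Z)\times\R$ induced by $\tp$. It commutes with $T(x,y)=(x,y+1)$. By the definition of $\rho(\varphi)$ there is an integer $r\ge1$ with
$$-rk_-<y\circ\Phi^r-y<rk_+\quad\mbox{on }{\mathbb A}.$$
Put $f=\frac1r\sum_{i=0}^{r-1}y\circ\Phi^i+{\rm const}$, where the constant makes $0$ a regular value. Then $f-y$ is bounded, and
\begin{equation}\label{e:f}
f\circ T=f+1,\qquad-k_-<f\circ\Phi-f<k_+ .
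\end{equation}

Let $U$ be the component of $\{f\le0\}$ that contains a neighborhood of the lower end of ${\mathbb A}$. For $j\in\Z$, the set $T^jU$ is the corresponding component of $\{f\le j\}$. The sets $\Phi^{\pm1}(U)$ are connected and contain a neighborhood of the lower end. So (\ref{e:f}) gives
$$\Phi(U)\subset T^{k_+}U,\qquad\Phi^{-1}(U)\subset T^{k_-}U.$$
Let $V$ be the union of $U$ with the bounded components of ${\mathbb A}\setminus U$. Filling in bounded components preserves inclusions and commutes with $\Phi$ and $T$. Hence
\begin{equation}\label{e:V}
\Phi(V)\subset T^{k_+}V,\qquad\Phi^{-1}(V)\subset T^{k_-}V.
\end{equation}

Now $V$ is a subsurface with compact smooth boundary, and both $V$ and its complement are connected. By the Jordan curve theorem $\partial V$ is a single circle, and it separates the two ends. The translates $T^j\partial V\subset\{f=j\}$ are pairwise disjoint. Therefore $\partial V$ projects to an embedded circle in $\T^2$ that is homotopic, and hence isotopic, to $K=\{y=0\}$. Choose a diffeomorphism $\chi_0$, isotopic to the identity, that maps this circle to $K$.

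Write $(\chi_0)_*\omega-\omega=d\alpha$, where $\omega=dx\wedge dy$. After subtracting a closed form we may assume that $\alpha$ vanishes on $TK$. The Moser vector field defined by $\alpha$ is then tangent to $K$. So we can correct $\chi_0$ to an area-preserving diffeomorphism $\chi$ that still maps our circle to $K$. By Moser's theorem with parameters, $\chi$ is symplectically isotopic to the identity.

A suitable lift of $\chi$ to ${\mathbb A}$ commutes with $T$ and maps $V$ to $\{y\le0\}$. For the conjugated map, (\ref{e:V}) says that for every integer $j$
$$y\le j\ \Rightarrow\ Y\le j+k_+,\qquad Y\le j\ \Rightarrow\ y\le j+k_- .$$
Taking $j=\lceil y\rceil$ in the first implication and $j=\lceil Y\rceil$ in the second gives (\ref{e:vert}). \hfill$\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{t:rot}.} Choose $A\in SL(2,\Z)$ with $Av=(1,0)$. The second coordinate of $Au$ is $\det(v,u)$. Conjugation by $A$ replaces $\rho(\varphi)$ and ${\cal N}(\varphi)$ by their images under $A$. By Proposition~\ref{p:conj} it does not change $\gamma$ or $\beta$. So we may assume that $v=(1,0)$.

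Next conjugate by the map $\chi$ of Lemma~\ref{l:straight}. Again $\gamma$ and $\beta$ are unchanged. So is ${\cal N}(\varphi)$, because the lifts of $\chi$ commute with all integer translations. We may thus assume (\ref{e:vert}) as well as (ii).

By (\ref{e:graph}) and (\ref{e:vert}), no point of $\Gamma(\varphi)$ has $p_1=k_-+1$ or $p_1=-(k_++1)$. A point of $\Gamma(\varphi)$ with $p_1=0$ and $p_2\in\{a,-b\}$ would solve $\tp(z)=z+av$ or $\tp(z)=z-bv$, which (ii) excludes. Theorem~\ref{t:lag} with $N=2$ now gives the bound $2(k_-+k_++2)+a+b$. \hfill$\Box$

\medskip\noindent{\bf Proof of Corollary~\ref{c:growth}.} Both intervals contain $0$. Write them as $[-w_-,w_+]$ and $[-\ell_-,\ell_+]$. Since ${\cal N}(\varphi^k)\subset\rho(\varphi^k)=k\rho(\varphi)$, Theorem~\ref{t:rot} applies to $\varphi^k$ with
$$k_\pm=\lfloor kw_\pm\rfloor+1,\qquad a=\lfloor k\ell_+\rfloor+1,\qquad b=\lfloor k\ell_-\rfloor+1 .$$
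The resulting bound is at most $2(kw+2)+(k\ell+2)+4$. \hfill$\Box$

\section{Proofs of Theorem~\ref{t:main} and Corollary~\ref{c:iter}}

We use three known facts.

\begin{description}
\item[(F1)] (Franks \cite{Fr}.) Let $\tilde f$ be a lift of a homeomorphism of $\T^2$ that is homotopic to the identity. If $u\in\Z^2$ lies in the interior of the rotation set of $\tilde f$, then $\tilde f(z)=z+u$ for some $z\in\R^2$.

\item[(F2)] (The planar flatness theorem, Hurkens \cite{Hu}.) Let $D\subset\R^2$ be compact and convex, with nonempty interior disjoint from $\Z^2$. Then for some primitive $v\in\Z^2$ the interval $\det(v,D)$ has length at most $\kappa=1+2/\sqrt3<2.155$.

\item[(F3)] (Dirichlet.) If $D\subset\R^2$ is a compact segment, possibly a point, that contains $0$, then $|\det(v,\cdot)|<1$ on $D$ for some primitive $v\in\Z^2$.
\end{description}

\noindent{\bf Proof of Theorem~\ref{t:main}.} Put $d=\lfloor\sqrt m\rfloor+1$. We first find a primitive $v$ for which the interval $\det(v,\rho(\varphi))$ has length at most $\kappa d$.

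If $\rho(\varphi)$ has empty interior, (F3) provides such a vector. Otherwise, since $d^2>m$, some coset $u_0+d\Z^2$ of $d\Z^2$ in $\Z^2$ is disjoint from ${\cal N}(\varphi)$. By (F1) it is disjoint from the interior of $\rho(\varphi)$. Then (F2), applied to $(\rho(\varphi)-u_0)/d$, provides $v$.

Write $\det(v,\rho(\varphi))=[-w_-,w_+]$ with $w_\pm\ge0$, and set $k_\pm=\lfloor w_\pm\rfloor+1$. Condition (i) of Theorem~\ref{t:rot} holds, and
$$k_-+k_+\le\lfloor\kappa d\rfloor+2 .$$
Let $a$ and $b$ be the least positive integers with $av\notin{\cal N}(\varphi)$ and $-bv\notin{\cal N}(\varphi)$. The $a+b-1$ vectors $jv$ with $-b<j<a$ all lie in ${\cal N}(\varphi)$, so $a+b\le m+1$. Theorem~\ref{t:rot} gives
$$\max\{\gamma(\varphi),\beta(\varphi)\}\le m+2\lfloor\kappa d\rfloor+9 .$$
For $m\le3$ we have $d=2$, and the right side equals $m+17\le m+5\sqrt m+12$. For $m\ge4$ it is at most $m+4.31\sqrt m+13.31\le m+5\sqrt m+12$. \hfill$\Box$

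\medskip\noindent{\bf Proof of Corollary~\ref{c:iter}.} If $\rho(\varphi)$ had interior points, the interior of $\rho(\varphi^k)=k\rho(\varphi)$ would contain a nonzero integer vector for large $k$. By (F1) this contradicts the hypothesis. So each $\rho(\varphi^k)$ is a segment containing $0$. By (F3), Theorem~\ref{t:rot} applies to $\varphi^k$ with $k_-=k_+=a=b=1$, and it gives the bound $10$. \hfill$\Box$

\section{Appendix: Generating functions and conjugation}

Let $S$ be a smooth function on $\T^N\times\R^k$ that equals a nondegenerate quadratic form outside a compact set. Define $\gamma(S)$ and $\beta(S)$ as in Definition~\ref{d:1}. It is immediate that both are $2$-Lipschitz in $S$ for the $C^0$-norm.

\begin{description}
\item[(A1)] (Barannikov \cite{Ba}.) If $S$ is a Morse function, its filtered Morse complex is a filtered direct sum of complexes $\langle x\rangle$ with $\partial x=0$ and complexes $\langle x,y\rangle$ with $\partial x=y$. The levels of the generators are critical values. The top and bottom degrees of $M_\infty$ are one-dimensional, so $c([\T^N])$ and $c(pt)$ are levels of summands of the first kind. The number $\beta(S)$ is the largest difference of levels in a summand of the second kind, or $0$ if there is none.

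\item[(A2)] For every $S$, the numbers $\gamma(S)$ and $\beta(S)$ lie in the set ${\cal D}(S)$ of differences of critical values of $S$. This follows from (A1) by $C^1$-approximation with Morse functions. Since ${\cal D}(S)$ is the set of critical values of $\Delta S$, it has measure zero by Sard's theorem.

\item[(A3)] (\cite{Sik,Th}.) Let $L_s$, $s\in[0,1]$, be a Hamiltonian isotopy of Lagrangian submanifolds that are Hamiltonian isotopic to the zero section. Then the $L_s$ have a continuous family of generating functions. In particular $\gamma(L_s)$ and $\beta(L_s)$ are continuous in $s$.
\end{description}

The following invariance is standard in Floer theory. We include a direct proof.

\begin{proposition}\label{p:conj}
Let $\varphi\in\Ham(\T^2)$. Let $\chi$ be an element of $SL(2,\Z)$, or a diffeomorphism of $\T^2$ that is symplectically isotopic to the identity. Then $\gamma(\chi\varphi\chi^{-1})=\gamma(\varphi)$ and $\beta(\chi\varphi\chi^{-1})=\beta(\varphi)$.
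\end{proposition}

\noindent{\bf Proof.} Let $S$ generate $\Gamma(\varphi)$. If $\chi=A\in SL(2,\Z)$, then (\ref{e:graph}) shows that $\Gamma(A\varphi A^{-1})$ is the image of $\Gamma(\varphi)$ under $(q,p)\mapsto(Aq,(A^T)^{-1}p)$. It is generated by $S(A^{-1}q,\eta)$, which has the same $\gamma$ and $\beta$ as $S$.

Now let $\chi_s$ be a symplectic isotopy from the identity to $\chi$. Then $\varphi_s=\chi_s\varphi\chi_s^{-1}$ is a smooth path in $\Ham(\T^2)$, hence a Hamiltonian isotopy. By (A3), $\gamma(\varphi_s)$ and $\beta(\varphi_s)$ are continuous in $s$. By (A2) it suffices to show that the set ${\cal D}$ does not depend on $s$.

The critical points of $S$ correspond to the fixed points of $\tp$ modulo $\Z^2$. A difference of two critical values is the integral of $p\,dq$ along a path in $\Gamma(\varphi)$ joining the corresponding points. With $\lambda=\frac12(x\,dy-y\,dx)$, formula (\ref{e:graph}) gives
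$$p\,dq=\tp^*\lambda-\lambda+\tfrac12\,d(yX-xY).$$
The function $yX-xY$ vanishes at the fixed points of $\tp$. So ${\cal D}(S)$ consists of the signed areas enclosed by the loops $\tp(\mu)-\mu$, where $\mu$ is a path in $\R^2$ between two fixed points of $\tp$. These areas are unchanged when $\tp$ is conjugated by a lift of $\chi_s$. \hfill$\Box$

\end{document}
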